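\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{Q.E.D.}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lc}{lc}

\begin{document}

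\title{\bf A proof of the bellows conjecture in hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bellows conjecture asserts that a flexible polyhedron keeps its volume while it flexes.
It was proved in Euclidean spaces by Sabitov \cite{Sa} and Gaifullin \cite{G1}.
Gaifullin \cite{G4} also proved it for bounded polyhedra in hyperbolic spaces of odd dimension.
We prove the conjecture in hyperbolic space of every dimension $n\geq 3$, for bounded polyhedra and for polyhedra with ideal vertices.
The method also gives an explicit necessary condition for a flexible spherical polyhedron to change its volume.
\end{abstract}

\maketitle

\section{Introduction}

In his work on articulated octahedra, Bricard \cite{Br} found closed polyhedral surfaces which can be deformed while every face stays rigid.
Connelly \cite{C1} later constructed an embedded example, and Gaifullin \cite{G2} constructed flexible polyhedra in Euclidean, spherical and hyperbolic spaces of all dimensions.
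The bellows conjecture \cite{C2} predicts that in dimension at least $3$ the enclosed volume does not change during such a deformation.

Suppose $K$ is a finite simplicial complex of pure dimension $n-1$ with vertex set $V$, and $Z=\sum_\sigma k_\sigma\sigma$ is an integral $(n-1)$-cycle of $K$.
The main example is an oriented pseudomanifold, where every $(n-2)$-simplex lies in exactly two $(n-1)$-simplices and $k_\sigma=\pm1$.
The letters $\sigma$, $F$, $G$ stand for oriented simplices of dimension $n-1$, $n-2$, $n-3$, and $[\sigma:F]$, $[F:G]$ are the incidence numbers.
We call $\sigma$ a facet and $F$ a ridge.
In $\RR^{n,1}$ with the form $\la x,y\ra=-x_0y_0+x_1y_1+\cdots+x_ny_n$, set
$$\HH^n=\{x\mid \la x,x\ra=-1,\ x_0>0\},\qquad \LL^n=\{x\mid \la x,x\ra=0,\ x_0>0\}.$$
A vector of $\LL^n$ represents an ideal point together with a horosphere.

\begin{definition}\label{def}
A hyperbolic polyhedron of type $(K,Z)$ is a map $x:V\rightarrow \HH^n\cup\LL^n$ with $\la x_u,x_v\ra<0$ for every edge $\{uv\}$.
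It is bounded if $x(V)\subset\HH^n$.
\begin{description}
\item[(1)] Each simplex of $K$ is mapped onto the convex hull of its vertices by normalizing convex combinations of the vectors $x_v$.
The volume $\Vol(x)$ is the integral over $\HH^n$ of the winding number of the image of $Z$, taken in the Klein model.
\item[(2)] A flexion is a continuous family $x(t)$ of such polyhedra for which $\la x_u(t),x_v(t)\ra$ is constant whenever $u=v$ or $\{uv\}$ is an edge.
\end{description}
\end{definition}

The inequality in Definition \ref{def} only forbids an edge with both ends at the same ideal point.
Self-intersections and degenerate simplices are allowed, and for an embedded polyhedron $\Vol$ is the enclosed volume up to sign.
For bounded polyhedra, a flexion is a deformation preserving the edge lengths.
In general, each facet moves rigidly together with the horospheres at its ideal vertices.

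In Euclidean space the conjecture was proved by Sabitov \cite{Sa} for $n=3$, see also Connelly-Sabitov-Walz \cite{CSW}, and by Gaifullin \cite{G1} in all dimensions.
It fails in the sphere, even in an open hemisphere \cite{A,G3}.
In hyperbolic space, Gaifullin proved it for bounded polyhedra when $n$ is odd \cite{G4}, and for every $n\geq3$ when the edges are sufficiently short in terms of $n$ and $|V|$ \cite{G5}.
To our knowledge, it has remained open in every even dimension $n\geq4$, and polyhedra with ideal vertices are not covered by these results in any dimension.
Our main result settles both cases.

\begin{theorem}\label{main}
Suppose $n\geq3$ and $x(t)$ is a flexion of a polyhedron in $\HH^n$, bounded or with ideal vertices.
Then $\Vol(x(t))$ is constant.
\end{theorem}

In the sphere we obtain the following result.
The definitions are recalled in Section \ref{section 4}.

\begin{theorem}\label{main spherical}
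Suppose $n\geq3$, $(K,Z)$ is an oriented pseudomanifold, and a polyhedron of type $(K,Z)$ in $\Sp^n$ has a flexion with nonconstant volume.
Then there are $c_F\in\{-1,0,1\}$ and an integer $m\neq0$ such that
$$\sum_F c_F\vol(F)=m\vol(\Sp^{n-2}).$$
In particular, the volume is constant in every flexion if the total $(n-2)$-volume of the ridges is less than $\vol(\Sp^{n-2})$.
\end{theorem}

This contains the statement of \cite{G5} that spherical polyhedra with sufficiently short edges keep their volume.

The proof has three steps.
The first is the Schl\"afli formula, which makes $d\Vol$ a constant multiple of $\sum_F\vol(F)\,dQ_F/Q_F$, where $Q_F$ is the exponentiated dihedral angle at $F$.
The second is to show that this form has no residues on the complex algebraic curve containing a flexion.
The third is Liouville's theorem.
The first and third steps follow Gaifullin \cite{G4}.
In place of the second step, he studies the analytic continuation of the volume of an $n$-simplex, and this is where the parity of $n$ enters.

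One lemma in our second step resembles an argument in Xu's proof \cite{X} of the Bowers-Stephenson conjecture.
There the degeneracy of a simplex is expressed by one Cayley-Menger determinant, as is possible in any dimension.
The determinant is treated as a quadratic polynomial in one variable, and the positivity of its discriminant leads to a description of all degenerate simplices, whose angles are $0$ or $\pi$.
Our second step concerns complex configurations.
At a pole of the curve, the ridges form cycles in complex quadrics of dimension $n-2$, so two adjacent ridges span a degenerate simplex.
The discriminant is again nonnegative, which forces the two ridges into one real hyperbolic space, where they meet at angle $0$ or $\pi$.
The residue is then a sum of signed volumes of cycles folded into $\HH^{n-2}$, and each of these is zero.

The cycles are constructed from trees of lattices \cite{Kn,Se}, in the spirit of Culler-Shalen \cite{CS}.
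Valuations were applied to the bellows conjecture in \cite{CSW}.
The closest precedent for our cycles is due to Gallet-Grasegger-Legersk\'y-Schicho \cite{GGLS}, who found edge cycles of signed length zero in flexible polyhedra in $\RR^3$.

Section \ref{section 2} proves Theorem \ref{main} for bounded polyhedra.
Section \ref{section 3} treats ideal vertices, and Section \ref{section 4} proves Theorem \ref{main spherical}.

\section{Volume of bounded flexible hyperbolic polyhedra}\label{section 2}

\subsection{Degenerate simplices in a complex quadratic space}

Denote by $\Gr(y_1,\dots,y_k)$ the Gram matrix $(\la y_i,y_j\ra)$.
Points $y_1,\dots,y_k$ of a hyperbolic space span a nondegenerate subspace with exactly one negative direction.
Hence their linear relations form the kernel of the Gram matrix, and
\begin{equation}\label{Gram sign}
\det\Gr(y_1,\dots,y_k)\leq0,
\end{equation}
with equality if and only if they span a degenerate simplex.

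Suppose $d\geq1$ and $E$ is a complex vector space of dimension $d+1$ with a nondegenerate symmetric bilinear form.
A tuple in $E$ is called \emph{hyperbolic} if it has the Gram matrix of a tuple of points in a hyperbolic space.
It is \emph{nondegenerate} if this matrix is invertible.
A \emph{real form} in $E$ is the image $H$ of $\HH^d$ under a real linear map $\RR^{d,1}\rightarrow E$ preserving the bilinear forms.

\begin{lemma}\label{real form}
Suppose $(y_1,\dots,y_d)$ is a nondegenerate hyperbolic tuple in $E$.
Then it lies in exactly one real form $H$.
Furthermore, $H$ contains every $y\in E$ for which $(y_1,\dots,y_d,y)$ is hyperbolic.
\end{lemma}

\begin{proof}
The orthogonal complement of $y_1,\dots,y_d$ is a nondegenerate complex line, so it contains exactly two vectors $\pm\nu$ with $\la\nu,\nu\ra=1$.
The real span $U$ of $y_1,\dots,y_d,\nu$ is isometric to $\RR^{d,1}$.
As $\la y_i,y_j\ra<0$, all $y_i$ lie on one sheet $H$ of its hyperboloid.
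The real span of any real form through the $y_i$ contains a unit normal to them, so it equals $U$.
This proves the first assertion.

Set $\lambda=\la y,\nu\ra$.
The $d+2$ vectors $y_1,\dots,y_d,y,\nu$ are linearly dependent, so their Gram determinant vanishes.
This is the quadratic equation
\begin{equation}\label{quadratic}
\det\Gr(y_1,\dots,y_d)\,\lambda^2-\det\Gr(y_1,\dots,y_d,y)=0.
\end{equation}
Its discriminant is nonnegative by (\ref{Gram sign}), so $\lambda$ is real.
Thus $y$ has real products with a basis of $U$, which gives $y\in U$.
Finally $\la y,y\ra=-1$ and $\la y,y_1\ra<0$, so $y\in H$.
\end{proof}

\begin{remark}
The two roots of $(\ref{quadratic})$ place $y$ on the two sides of the hyperplane through $y_1,\dots,y_d$.
So two nondegenerate hyperbolic $d$-simplices in $E$ with a common $(d-1)$-face meet at angle $0$ or $\pi$ in a real form.
\end{remark}

Fix an alternating $(d+1)$-linear form $D$ on $E$ with
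\begin{equation}\label{D}
D(y_0,\dots,y_d)^2=-\det\Gr(y_0,\dots,y_d).
\end{equation}
By (\ref{Gram sign}), $D$ is real on hyperbolic tuples, and it orients every real form.
For an oriented simplex $F$ whose vertices form a hyperbolic $(d+1)$-tuple, write $D(F)$ for the value of $D$ on the vertices.
Write $\vol(F)\geq 0$ for the $d$-volume of a hyperbolic simplex with the same Gram matrix.

\begin{proposition}\label{folding}
Suppose $c=\sum_Fc_FF$ is a finite integral simplicial $d$-chain whose vertices are mapped to $E$ so that every $F$ is hyperbolic.
If every nondegenerate $(d-1)$-simplex has coefficient zero in $\partial c$, then
$$\sum_Fc_F\,\sgn D(F)\,\vol(F)=0.$$
\end{proposition}

\begin{proof}
Discard the simplices $F$ with no nondegenerate $(d-1)$-face, which affects neither the hypothesis nor the sum.
By Lemma \ref{real form}, each remaining $F$ lies in exactly one real form.
Write $c=\sum_Hc_H$ accordingly.
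All simplices containing a given nondegenerate $(d-1)$-simplex lie in the same real form.
Therefore each $\partial c_H$ consists of degenerate simplices only.

Regard $c_H$ as a chain of geodesic simplices in $H\cong\HH^d$, and set
\begin{equation}\label{mu}
\mu_H=\sum_{F\subset H}c_F\,\sgn D(F)\,\mathbf{1}_F,
\end{equation}
where $\mathbf{1}_F$ is the indicator function of the convex hull of $F$.
For every compactly supported $(d-1)$-form $\eta$ on $H$, Stokes' theorem gives
$$\int_H\mu_H\,d\eta=\int_{c_H}d\eta=\int_{\partial c_H}\eta=0.$$
So $\mu_H$ is constant almost everywhere.
It is integrable and $H$ has infinite volume, so the constant is zero.
Integrating (\ref{mu}) and summing over $H$ completes the proof.
\end{proof}

\subsection{Variation of the volume}\label{variation}

A \emph{framing} of a flexion $x(t)$ consists of a polyhedron $p$ and smooth paths $g_\sigma(t)\in SO^+(n,1)$, one for each facet, with $x_v(t)=g_\sigma(t)p_v$ for $v\in\sigma$.

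For each nondegenerate ridge $F$, let $p_F$ be the ordered tuple of its vertex vectors.
Choose an orthonormal basis $a_F,b_F$ of $p_F^\perp$ with $\det(p_F,a_F,b_F)>0$, and set
$$e_F=\frac{a_F-ib_F}{\sqrt2},\qquad f_F=\frac{a_F+ib_F}{\sqrt2}.$$
These vectors are isotropic, $\la e_F,f_F\ra=1$, and
\begin{equation}\label{positive}
-i\det(p_F,e_F,f_F)=\det(p_F,a_F,b_F)>0.
\end{equation}
Choose a facet $\sigma_F\supset F$.
For every $\sigma\supset F$, the map $g_{\sigma_F}^{-1}g_\sigma$ fixes $p_F$ and has determinant $1$.
So it acts on $p_F^\perp$ by
\begin{equation}\label{Q sigma}
e_F\mapsto Q_{\sigma F}\,e_F,\qquad f_F\mapsto Q_{\sigma F}^{-1}f_F.
\end{equation}
Set
\begin{equation}\label{Q}
Q_F=\prod_{\sigma\supset F}Q_{\sigma F}^{\,k_\sigma[\sigma:F]}.
\end{equation}
Here $Q_{\sigma F}=e^{i\theta_{\sigma F}}$, where $\theta_{\sigma F}(t)$ is the angle of rotation, and $Q_F=e^{i\theta_F}$ with $\theta_F=\sum_\sigma k_\sigma[\sigma:F]\theta_{\sigma F}$.
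For a pseudomanifold with nondegenerate facets, $\theta_F$ is the dihedral angle up to sign and an additive constant.

The next lemma is the classical Schl\"afli formula, see for example \cite{G4,So}.
We include a proof because degenerate simplices are allowed.

\begin{lemma}\label{Schlafli}
For a framed flexion of a bounded polyhedron,
\begin{equation}\label{Schlafli formula}
\frac{d}{dt}\Vol(x(t))=-\frac1{n-1}\sum_F\vol(F)\,\theta_F'(t),
\end{equation}
where the sum runs over the nondegenerate ridges.
\end{lemma}

\begin{proof}
The volume form of $\HH^n$ at $y$ is $\Omega=\det(y,\cdot,\dots,\cdot)$.
Identify $\Lambda^2\RR^{n,1}$ with $\mathfrak{so}(n,1)$ by $(a\wedge b)y=\la a,y\ra b-\la b,y\ra a$.
Define an $(n-2)$-form $\omega_A$ on $\HH^n$, linear in $A\in\mathfrak{so}(n,1)$, by
$$\omega_{a\wedge b}|_y(w_1,\dots,w_{n-2})=\det(y,w_1,\dots,w_{n-2},a,b).$$
The vectors $a+\la a,y\ra y$ and $b+\la b,y\ra y$ are tangent at $y$.
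So for an $(n-1)$-tuple $w$ of tangent vectors,
$$d\omega_{a\wedge b}(w)=(n-1)\det(w,a,b)=-(n-1)\det(y,(a\wedge b)y,w).$$
Thus $d\omega_A=-(n-1)\iota_A\Omega$, where $\iota_A$ is contraction with the field $y\mapsto Ay$.

The facet $\sigma$ moves with the velocity field $A_\sigma=g_\sigma'g_\sigma^{-1}$.
Setting $A_F=\sum_\sigma k_\sigma[\sigma:F]A_\sigma$, we get
$$\frac{d}{dt}\Vol=\sum_\sigma k_\sigma\int_\sigma\iota_{A_\sigma}\Omega=-\frac1{n-1}\sum_F\int_F\omega_{A_F}.$$
Degenerate ridges contribute zero.
For a nondegenerate ridge, we have $A_\sigma-A_{\sigma_F}=\theta_{\sigma F}'\,B$ with $B=g_{\sigma_F}a_F\wedge g_{\sigma_F}b_F$.
Since $\sum_\sigma k_\sigma[\sigma:F]=0$, it follows that $A_F=\theta_F'B$.
Finally, $\omega_B$ restricts to the volume form of $F$.
\end{proof}

\subsection{Vanishing of the residues}\label{residues}

Set $\KK=\CC((s))$ and $\OO=\CC[[s]]$, and let $\ord$ be the order in $s$.
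In a nondegenerate quadratic space over $\KK$, a \emph{self-dual lattice} is the $\OO$-span of a basis whose Gram matrix is invertible over $\OO$.
Every unit of $\OO$ is a square, so such a lattice has an orthonormal basis.
Following Kneser \cite{Kn}, we call two self-dual lattices \emph{neighbors} if they can be written as
\begin{equation}\label{neighbors}
L=N\oplus\OO e\oplus\OO f,\qquad L'=N\oplus\OO se\oplus\OO s^{-1}f,
\end{equation}
where $e,f$ are isotropic, orthogonal to $N$, and $\la e,f\ra=1$.
The \emph{neighbor graph} has the self-dual lattices as vertices and the pairs of neighbors as edges.
The following fact is standard.

\begin{lemma}\label{tree}
The neighbor graph of a $3$-dimensional space is a tree, if it is nonempty.
\end{lemma}

\begin{proof}
Identify the space with $\mathfrak{sl}_2(\KK)$, equipped with the trace form, so that one self-dual lattice is $\mathfrak{sl}_2(\OO)$.
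The special orthogonal group is $PGL_2(\KK)$ acting by conjugation, and the stabilizer of this lattice is $PGL_2(\OO)$.
In (\ref{neighbors}), $N$ is spanned by a unit vector, so the orthogonal group is transitive on vertices and on oriented edges.
So is $PGL_2(\KK)$, because $-1$ has determinant $-1$ and fixes every lattice.
One edge joins $\mathfrak{sl}_2(\OO)$ to its conjugate by $\mathrm{diag}(s,1)$.
Hence the graph is the Bruhat-Tits tree of $PGL_2(\KK)$, see \cite[Chapter II, \S1]{Se}.
\end{proof}

Let $\Gamma$ be the neighbor graph of $W=\RR^{n,1}\otimes_\RR\KK$.
For an oriented edge $\ve=(L,L')$ as in (\ref{neighbors}), set
$$E_\ve=(L\cap L')/s(L+L')\cong N/sN.$$
The bilinear form modulo $s$ makes $E_\ve$ a nondegenerate complex quadratic space of dimension $n-1$.
Denote the class of $y\in L\cap L'$ by $\overline y$, and set
$$D_\ve(\overline y_1,\dots,\overline y_{n-1})=-i\det(y_1,\dots,y_{n-1},e,f)\bmod s.$$

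\begin{lemma}\label{orientation}
The form $D_\ve$ depends only on $\ve$, satisfies $(\ref{D})$, and changes sign when $\ve$ is reversed.
\end{lemma}

\begin{proof}
We have $s(L+L')=sL+\OO f$ and $L\cap L'=\{y\in L\mid\la y,f\ra\in s\OO\}$.
The first identity shows that the representatives $y_j$ do not matter.
For another decomposition (\ref{neighbors}) with vectors $\tilde e,\tilde f$, the two identities give a unit $u$ with $\tilde f\equiv uf$ modulo $sL$ and $\tilde e\equiv u^{-1}e$ modulo $L\cap L'$.
Any $n+1$ vectors of $L\cap L'$ have determinant in $s\OO$, so $D_\ve$ is unchanged.
Equation (\ref{D}) follows by taking $y_j\in N$, since $\det^2=-\det\Gr$ on $W$ and $\det\Gr(e,f)=-1$.
Reversing $\ve$ replaces $(e,f)$ by $(s^{-1}f,se)$.
\end{proof}

The following proposition is the heart of the proof.

\begin{proposition}\label{no residue}
Suppose $p$ is a bounded polyhedron in $\HH^n$, $n\geq3$, and $g_\sigma\in SO(W)$ are such that $x_v=g_\sigma p_v$ does not depend on the facet $\sigma\ni v$.
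For nondegenerate ridges, define $Q_F\in\KK^\times$ by $(\ref{Q sigma})$ and $(\ref{Q})$.
Then
$$\sum_F\vol(F)\ord Q_F=0.$$
\end{proposition}

\begin{proof}
Attach to each facet the vertex $L_\sigma=g_\sigma\OO^{n+1}$ of $\Gamma$.
For a simplex $\tau$ of $K$, let $U_\tau\subset\RR^{n,1}$ be the span of the $p_v$, $v\in\tau$, and call its dimension the rank of $\tau$.
The module $N_\tau=g_\sigma(U_\tau\otimes\OO)$ does not depend on $\sigma\supset\tau$.
As $U_\tau$ is nondegenerate,
\begin{equation}\label{splitting}
L_\sigma=N_\tau\oplus g_\sigma(U_\tau^\perp\otimes\OO)
\end{equation}
is an orthogonal sum of self-dual lattices in their spans.

We attach a tree $\TT_\tau\subset\Gamma$ to two kinds of simplices.
\begin{description}
\item[(1)] If $\tau$ has rank $n-2$, then $N_\tau^\perp$ has dimension $3$.
Let $\TT_\tau$ be the image of its neighbor graph under $M\mapsto N_\tau\oplus M$.
It is a tree by Lemma \ref{tree}, and by (\ref{splitting}) it contains $L_\sigma$ for all $\sigma\supset\tau$.
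\item[(2)] If $F$ is a nondegenerate ridge, put $e=g_{\sigma_F}e_F$ and $f=g_{\sigma_F}f_F$.
Let $\TT_F$ be the line with consecutive vertices
$$L_j=N_F\oplus\OO s^je\oplus\OO s^{-j}f,\qquad j\in\ZZ.$$
By (\ref{Q sigma}), for $\sigma\supset F$ we have $L_\sigma=L_j$ with $j=\ord Q_{\sigma F}$.
\end{description}
Suppose $G$ is a nondegenerate $(n-3)$-simplex, so that it has rank $n-2$.
For a ridge $F\supset G$, either $N_F=N_G$ or $N_F$ is obtained from $N_G$ by adding an orthogonal unit vector.
In both cases
\begin{equation}\label{inclusion}
\TT_F\subset\TT_G.
\end{equation}

Let $F$ be a ridge of rank at least $n-2$.
Since $\sum_\sigma k_\sigma[\sigma:F]=0$, there is a unique finite $1$-chain $\gamma_F$ in the tree $\TT_F$ with
\begin{equation}\label{gamma}
\partial\gamma_F=\sum_\sigma k_\sigma[\sigma:F]\,L_\sigma.
\end{equation}
For ridges of smaller rank, set $\gamma_F=0$.
If $G$ is nondegenerate, (\ref{gamma}) holds for all $F\supset G$.
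So $\sum_F[F:G]\gamma_F$ is a $1$-cycle, because $\partial\partial\sigma=0$.
By (\ref{inclusion}) it lies in a tree, and therefore
\begin{equation}\label{cycle}
\sum_F[F:G]\,\gamma_F=0.
\end{equation}

Orient the edges of $\Gamma$ arbitrarily, let $\gamma_F(\ve)$ be the coefficient of $\ve$ in $\gamma_F$, and consider the $(n-2)$-chain
$$c_\ve=\sum_F\gamma_F(\ve)\,F.$$
If $\ve=(L,L')$ and $\gamma_F(\ve)\neq0$, then $N_F\subset L\cap L'$.
So the classes $\overline x_v\in E_\ve$, $v\in F$, are defined, and they have the same Gram matrix as $p_F$.
By (\ref{cycle}), no nondegenerate simplex occurs in $\partial c_\ve$.
Proposition \ref{folding} with $d=n-2$ gives
\begin{equation}\label{each edge}
\sum_F\gamma_F(\ve)\,\sgn D_\ve(F)\,\vol(F)=0.
\end{equation}

Now let $F$ be nondegenerate.
By Lemma \ref{orientation}, the product $\gamma_F(\ve)\sgn D_\ve(F)$ does not depend on the orientation of $\ve$.
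On the edges $\ve=(L_j,L_{j+1})$ of $\TT_F$ we have $D_\ve(F)>0$ by (\ref{positive}).
Evaluating the function $L_j\mapsto j$ on (\ref{gamma}), we obtain
\begin{equation}\label{order}
\sum_\ve\gamma_F(\ve)\,\sgn D_\ve(F)=\sum_\sigma k_\sigma[\sigma:F]\ord Q_{\sigma F}=\ord Q_F.
\end{equation}
Summing (\ref{each edge}) over $\ve$ completes the proof.
\end{proof}

\subsection{Proof of the bellows conjecture for bounded polyhedra}\label{proof bounded}

Let $\Sigma$ be the set of polyhedra of type $(K,Z)$ with the prescribed products $\la x_u,x_v\ra$ on vertices and edges.
It is semialgebraic, and $\Vol$ is continuous on it.
Two points in one connected component of a semialgebraic set are joined by a continuous semialgebraic path.
Outside finitely many parameter values such a path is Nash, that is, analytic and algebraic \cite[Chapters 2 and 8]{BCR}.
So it suffices to show that $\Vol$ is constant along a Nash arc $x(t)$ near any parameter $t_0$.

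Set $p=x(t_0)$.
The linear relations among the vertices of a facet $\sigma$ are determined by their Gram matrix, so $p_v\mapsto x_v(t)$ extends to an isometry between the spans.
Take an orthonormal basis of $U_\sigma^\perp$, project it to the orthogonal complement of the moving span, and apply the Gram-Schmidt process.
This gives a Nash framing $g_\sigma(t)$ near $t_0$.

The entries of the $g_\sigma$ generate a finite extension of $\CC(t)$, which is the function field of a compact Riemann surface $X$.
The $Q_F$ are nonzero elements of this field.
Laurent expansion at a point $P\in X$ embeds the field in $\KK$ and preserves all algebraic identities satisfied by the $g_\sigma$.
By Proposition \ref{no residue},
$$\sum_F\vol(F)\ord_PQ_F=0\qquad\mbox{for every }P\in X.$$
Hence the function $h=\sum_F\vol(F)\log|Q_F|$ extends to a harmonic function on $X$, and it is constant.
Thus
$$\sum_F\vol(F)\frac{dQ_F}{Q_F}=2\partial h=0.$$
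Along the arc this says $\sum_F\vol(F)\theta_F'=0$, and $\Vol$ is constant by Lemma \ref{Schlafli}. \qed

\begin{remark}
A semialgebraic set has finitely many components.
So polyhedra of given type and edge lengths in $\HH^n$ have only finitely many volumes.
Gaifullin-Ignashchenko \cite{GI} showed that the Dehn invariant of a bounded flexible hyperbolic polyhedron is constant whenever the polyhedron satisfies the bellows conjecture.
This now applies in every dimension $n\geq3$.
\end{remark}

\section{Volume of flexible hyperbolic polyhedra with ideal vertices}\label{section 3}

\subsection{Variation of the volume}

By the inequality in Definition \ref{def}, every simplex with at least two vertices still spans a nondegenerate subspace with one negative direction.
So framings, $Q_F$ and $\theta_F$ are defined as in Subsection \ref{variation}.
For an ideal vertex $v$, consider the horospheres
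$$S_v(r)=\{y\in\HH^n\mid-\la y,x_v\ra=r\}.$$
If $n\geq4$, the ridges have finite volume.
If $n=3$, the ridges are edges, and $\vol(F)$ now denotes the signed length of $F$ after each ideal end $v$ is cut off at $S_v(\frac12)$.
This number is constant during a flexion.

\begin{lemma}\label{Schlafli ideal}
For polyhedra with ideal vertices and $n\geq3$, $\Vol$ is continuous on $\Sigma$, and $(\ref{Schlafli formula})$ holds for every framed flexion.
\end{lemma}

\begin{proof}
For small $r$, cut off each simplex along $S_v(r)$ at each of its ideal vertices $v$.
As subsets of $K$, the removed parts are disjoint and are the same for all $x\in\Sigma$.
The truncated chain $Z_r$ has boundary $\sum_vB_v$, where $B_v=\sum_{\sigma\ni v}k_\sigma B_{\sigma v}$ is an $(n-2)$-cycle in $S_v(r)$.
Let $C_v$ be the Euclidean cone in $S_v(r)$ over $B_v$ from one of its vertices.
Let $\Vol_r$ be the volume enclosed by the compact cycle $Z_r-\sum_vC_v$.

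Use the upper half-space model with $v$ at infinity and $S_v(r)$ at height $1/r$.
The vertical projections of $B_v$ and $C_v$ do not depend on $r$.
The difference $\Vol-\Vol_r$ is the sum of the signed volumes above the $C_v$, so it is $O(r^{n-1})$, locally uniformly on $\Sigma$.
This proves continuity.

For a framed flexion, let $A_v$ be one of the fields $A_\sigma$ with $\sigma\ni v$.
The velocity of $C_v$ differs from $A_v$ by a field tangent to $S_v(r)$, which has no flux through $C_v$.
The proof of Lemma \ref{Schlafli} therefore gives
$$-(n-1)\frac{d}{dt}\Vol_r=\sum_F\vol(F_r)\,\theta_F'+\sum_v\sum_{\sigma\ni v}k_\sigma\int_{B_{\sigma v}}\omega_{A_\sigma-A_v},$$
where $F_r$ is the truncated ridge.
As $(A_\sigma-A_v)x_v=0$, the field $A_\sigma-A_v$ is a horizontal Euclidean Killing field in the upper half-space.
It stays bounded under conjugation by the dilation taking $S_v(r)$ to height $1$.
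Hence $\omega_{A_\sigma-A_v}$ has bounded norm on $B_{\sigma v}$, and the last sum is $O(r^{n-2})$, locally uniformly in $t$.

Integrate over a compact interval of $t$ and let $r\rightarrow0$.
If $n\geq4$, then $\vol(F_r)\rightarrow\vol(F)$, and (\ref{Schlafli formula}) follows.
If $n=3$, then $\vol(F_r)=\vol(F)-j_F\log(2r)$, where $j_F$ is the number of ideal ends of $F$.
All other terms converge, so the total coefficient of $\log(2r)$ is zero, and (\ref{Schlafli formula}) follows again.
\end{proof}

\subsection{Vanishing of the residues}

We keep the notation of Subsection \ref{residues}.
The trees $\TT_F$, the chains $\gamma_F$ and the identity (\ref{order}) involve only ridges, so they are unchanged.
The one new difficulty occurs for $n=3$, where $G$ may be an ideal vertex.
Then $U_G$ is isotropic and (\ref{cycle}) is no longer available.
The next lemma replaces it.

\begin{lemma}\label{potential}
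Suppose $n=3$ and the edges of $\Gamma$ are oriented arbitrarily.
There are functions $\varphi_\ve:E_\ve\setminus\{0\}\rightarrow\RR$ with the following properties.
\begin{description}
\item[(1)] If $F$ is an edge of $K$ from $u$ to $v$ and $\gamma_F(\ve)\neq0$, then
$$\varphi_\ve(\overline x_v)-\varphi_\ve(\overline x_u)=\sgn D_\ve(F)\,\vol(F).$$
\item[(2)] Suppose $x\in W$ is isotropic and $z$ is a finite $1$-cycle of $\Gamma$, such that $\overline x\in E_\ve$ is defined and nonzero for every edge $\ve$ of $z$.
Then $\sum_\ve z(\ve)\varphi_\ve(\overline x)=0$.
\end{description}
\end{lemma}

\begin{proof}
Write $\ve$ as in (\ref{neighbors}).
Choose an isotropic basis $w_+,w_-$ of $N$ with $\la w_+,w_-\ra=-\frac12$, ordered so that $D_\ve(\overline w_-,\overline w_+)=\frac12$.
Set
$$\varphi_\ve(a\overline w_++b\overline w_-)=\kappa_\ve+
\begin{cases}\log|a|,&a\neq0,\\-\log|b|,&a=0,\end{cases}$$
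where the constant $\kappa_\ve$ will be chosen below.

If $F$ is degenerate, then $x_u=x_v$ and (1) is trivial.
Otherwise $U_F$ is mapped isometrically into $E_\ve$, and the geodesic through $F$ becomes
$$y(\rho)=\lambda \exp(\rho)\,\overline w_++\lambda^{-1}\exp(-\rho)\,\overline w_-,\qquad\rho\in\RR,$$
for some $\lambda\in\CC^\times$.
Here $\rho$ is arc length and $D_\ve(y(\rho),y(\rho'))=\sinh(\rho'-\rho)$.
We have $\varphi_\ve(y(\rho))=\rho+\log|\lambda|+\kappa_\ve$.
An ideal end $\overline x$ is a positive multiple of $\lambda\overline w_+$ or of $\lambda^{-1}\overline w_-$.
In both cases $\varphi_\ve(\overline x)=\varphi_\ve(y(\rho))$ at the point where $-\la y(\rho),\overline x\ra=\frac12$.
This proves (1).

For (2), we project $\Gamma$ to a tree in two ways.
Let $[\cdot,\cdot]$ be the determinant on $\KK^2$, and identify $W$ with $\KK^2\otimes\KK^2$ so that
$$\la\xi\otimes\xi',\eta\otimes\eta'\ra=\tfrac12[\xi,\eta][\xi',\eta'].$$
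The isotropic vectors are the pure tensors, and $SO(W)$ consists of the maps $A\otimes A'$ with $\det A\det A'=1$.
The bases $(e,w_+,w_-,f)$ of all edges have the same Gram matrix and the same determinant, so they lie in one orbit of $SO(W)$.
For a suitable identification, each of them therefore has the form
$$(\alpha\otimes\alpha',\ \alpha\otimes\beta',\ \beta\otimes\alpha',\ 2\beta\otimes\beta'),\qquad[\alpha,\beta][\alpha',\beta']=1.$$
After rescaling the two bases of $\KK^2$ by inverse units, we may assume that both brackets are powers of $s$.
Then
$$L=(\OO\alpha+\OO\beta)\otimes(\OO\alpha'+\OO\beta'),\qquad
sL'=(\OO s\alpha+\OO\beta)\otimes(\OO s\alpha'+\OO\beta').$$
A tensor product of two lattices determines each factor up to homothety.
Taking the two factors gives two graph maps $\pi,\pi'$ from $\Gamma$ to the tree $T$ of homothety classes of $\OO$-lattices in $\KK^2$ \cite[Chapter II, \S1]{Se}.

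Call a basis $(\alpha,\beta)$ adapted to an oriented edge $\delta$ of $T$ if $[\alpha,\beta]$ is a power of $s$ and $\delta$ runs from $\OO\alpha+\OO\beta$ to $\OO s\alpha+\OO\beta$.
For such a basis, define a function on $\KK^2\setminus\{0\}$ by
$$\psi_{\alpha,\beta}(a\alpha+b\beta)=
\begin{cases}\log|\lc a|,&\ord a\leq\ord b,\\-\log|\lc b|,&\ord a>\ord b,\end{cases}$$
where $\lc$ denotes the leading coefficient.
Up to a common power of $s$, any other adapted basis is $(u_1\alpha+u_2\beta,\ su_3\alpha+u_4\beta)$ with $u_j\in\OO$ and $u_1(0)u_4(0)=1$.
This change subtracts the constant $\log|u_1(0)|$ from $\psi_{\alpha,\beta}$.
The basis $(\beta,-s\alpha)$ is adapted to the reversed edge and gives $-\psi_{\alpha,\beta}$.
So we can fix one such function $\psi_\delta$ for every oriented edge $\delta$ of $T$, with $\psi_{-\delta}=-\psi_\delta$.

Let $x=\xi\otimes\xi'$ with $\xi=a\alpha+b\beta$ and $\xi'=a'\alpha'+b'\beta'$.
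The condition $x\in L\cap L'$ means that $aa'\in s\OO$ and $ab',ba',bb'\in\OO$, and then
$$\overline x=(ab')(0)\,\overline w_++(ba')(0)\,\overline w_-.$$
If $ab'$ is a unit, then $\ord a\leq\ord b$ and $\ord a'>\ord b'$.
If $ba'$ is a unit, then $\ord a>\ord b$ and $\ord a'\leq\ord b'$.
In both cases $\varphi_\ve(\overline x)=\kappa_\ve+\psi_{\alpha,\beta}(\xi)-\psi_{\alpha',\beta'}(\xi')$.
Hence we can choose $\kappa_\ve$, independently of $x$, so that
$$\varphi_\ve(\overline x)=\psi_{\pi(\ve)}(\xi)-\psi_{\pi'(\ve)}(\xi').$$
The cycles $\pi_*z$ and $\pi'_*z$ vanish because $T$ is a tree.
This proves (2).
\end{proof}

\begin{proposition}\label{no residue ideal}
Proposition $\ref{no residue}$ remains true if $p$ has ideal vertices.
\end{proposition}

\begin{proof}
Suppose first that $n\geq4$, so that $d=n-2\geq2$.
In the definition of a hyperbolic tuple, allow vectors of the light cone, subject to $\la y_i,y_j\ra<0$ for $i\neq j$.
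Add the image of $\LL^d$ to each real form.
The inequality (\ref{Gram sign}) and its equality case hold for tuples of at least two vectors, so the proof of Lemma \ref{real form} applies, with $\la y,y\ra\in\{-1,0\}$ in its last line.
The proof of Proposition \ref{folding} applies because $d$-simplices have finite volume.
Every $(n-3)$-simplex has at least two vertices, so (\ref{splitting}) holds for all simplices used in the proof of Proposition \ref{no residue}, and that proof is unchanged.

Suppose $n=3$.
Every ridge has rank at least $1$, so (\ref{gamma}) holds for all ridges, and $z_v=\sum_F[F:v]\gamma_F$ is a $1$-cycle for every vertex $v$.
If $v\in F$ and $\gamma_F(\ve)\neq0$, then $\overline x_v\in E_\ve$ is nonzero, since it has nonzero product with the other end of $F$.
By (\ref{order}) and Lemma \ref{potential} (1),
$$\sum_F\vol(F)\ord Q_F=\sum_{v\in V}\sum_\ve z_v(\ve)\,\varphi_\ve(\overline x_v).$$
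For a finite vertex $v$ we have $z_v=0$ by (\ref{cycle}).
For an ideal vertex the inner sum is zero by Lemma \ref{potential} (2).
\end{proof}

\subsection{Proof of the bellows conjecture for polyhedra with ideal vertices}

The set $\Sigma$ is again semialgebraic, and $\Vol$ is continuous on it by Lemma \ref{Schlafli ideal}.
Facets span nondegenerate subspaces with positive definite complements, so Nash arcs have local Nash framings as in Subsection \ref{proof bounded}.
By Proposition \ref{no residue ideal}, the function $\sum_F\vol(F)\log|Q_F|$ extends harmonically to the associated compact Riemann surface, so it is constant.
Hence $\sum_F\vol(F)\theta_F'=0$, and $\Vol$ is constant by Lemma \ref{Schlafli ideal}.
This completes the proof of Theorem \ref{main}. \qed

\section{Volume of flexible spherical polyhedra}\label{section 4}

A spherical polyhedron of type $(K,Z)$ is a map $x:V\rightarrow\Sp^n\subset\RR^{n+1}$ which sends the vertices of each simplex into some open hemisphere.
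A flexion is a continuous family with constant edge lengths.
The winding number is defined up to an additive integer, so $\Vol(x)$ is defined modulo $\vol(\Sp^n)$.

\begin{proof}[Proof of Theorem \ref{main spherical}]
We follow Section \ref{section 2} with the Euclidean form on $\RR^{n+1}$ in place of the Lorentzian form.
Gram determinants are now nonnegative, and (\ref{D}) becomes $D^2=\det\Gr$, which $D_\ve$ satisfies with the same definition.
Real forms are copies of $\Sp^d$.
The discriminant of (\ref{quadratic}) is still nonnegative, so Lemma \ref{real form} holds.
In Lemma \ref{Schlafli} the tangential part of $a$ is $a-\la a,y\ra y$, which reverses the sign in (\ref{Schlafli formula}).
The chains $\gamma_F$ and $c_\ve$ and the identities (\ref{cycle}) and (\ref{order}) are unchanged.

The only step which fails is the end of the proof of Proposition \ref{folding}.
For the chain $c_\ve$ and a real form $H\subset E_\ve$, the function $\mu_H$ is still almost everywhere equal to an integer $m_{\ve,H}$, since $\Sp^{n-2}$ is connected.
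This integer need not be zero, and integration gives
\begin{equation}\label{degree}
\sum_{F\subset H}\gamma_F(\ve)\,\sgn D_\ve(F)\,\vol(F)=m_{\ve,H}\vol(\Sp^{n-2}).
\end{equation}
If all $m_{\ve,H}$ vanish for all Nash arcs in $\Sigma$ and all points of their Riemann surfaces, then Subsection \ref{proof bounded} shows that the volume is constant in every flexion.
So some $m_{\ve,H}$ is nonzero.
For a pseudomanifold, the right side of (\ref{gamma}) is a difference of two vertices, and $\gamma_F$ is a simple path in a tree.
Thus $\gamma_F(\ve)\in\{-1,0,1\}$, and (\ref{degree}) is the required relation.
\end{proof}

\end{document}
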